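# Rounding Large Independent Sets With and Without Expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm that finds an independent set of size $n^{1-O(\varepsilon^2)}$ in any $n$-vertex graph that has one of size $(1/2-\varepsilon)n$. The previous guarantee, $n^{1-O(\varepsilon)}$, comes from the rounding of Karger, Motwani and Sudan. Bafna, Hsieh and Kothari went beyond it by assuming that the graph is an expander. Our algorithm needs no such assumption.

The rounding weights the vertices by an exponential of a Gaussian process and removes a greedy fractional matching. To analyze it, we turn the matchings into a random walk on pairs (vertex, Gaussian vector) that preserves the product measure. This gives a form of Arora–Rao–Vazirani chaining whose steps compose exactly.

We also study what expansion adds. For each $\lambda<1-1/\sqrt2$, we determine the exact approximability of independent set on regular graphs with boundedly many eigenvalues below $-\lambda$. Finding a linear-sized independent set is easy when the independence ratio exceeds $1/(4-2\lambda)$, and is NP-hard otherwise. Finally, we show that the task is NP-hard on exactly 3-colorable graphs with a constant spectral gap.

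## 1 Introduction

If an $n$-vertex graph has an independent set of size $(1/2+\varepsilon)n$, then deleting a maximal matching leaves an independent set of size $2\varepsilon n$. Just below one half, the problem changes character. Given an independent set of size $(1/2-\varepsilon)n$, finding any linear-sized one is NP-hard. This was long known under the Unique Games Conjecture [KR08, BK09], and now follows from the factor-two hardness of vertex cover [OAI26a].

The question is therefore how large a polynomial factor must be lost. Semidefinite rounding in the style of Karger, Motwani and Sudan [KMS98, AK98] finds $n^{1-O(\varepsilon)}$ independent vertices. Bafna, Hsieh and Kothari [BHK25] record this as the worst-case benchmark. There has since been progress on coloring 3-colorable graphs [BHL26, DKYY26] and on independent sets of small density [Lov26]. We know of no improvement to the linear dependence on $\varepsilon$.

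**Prior Works and the Role of Expansion.** To beat the benchmark, [BHK25] assume that the graph is a regular *one-sided expander*: the second eigenvalue $\lambda_2$ of its random walk matrix is bounded away from 1. They find linear-sized independent sets in two cases:

- the independence ratio is $1/2-\varepsilon$ for small $\varepsilon$, and $\lambda_2\le 1-40\varepsilon$;
- the graph is almost 3-colorable, and $\lambda_2\le 10^{-4}$.

Buhai, Hua, Steurer and Vári-Kakas [BHSV25] and Hsieh [Hsi25] strengthened these results for $\lambda_2$ near 0. In particular, at independence ratio $\alpha$, Hsieh finds an independent set whose density tends to $2\alpha-1/2$ as $\lambda_2\to0$.

**This Work.** We return to the problem that motivated these assumptions.

> *Can a polynomial-time algorithm beat $n^{1-O(\varepsilon)}$ on all graphs?*

It can, by a quadratic factor in the exponent.

**Theorem 1.** *Fix $0<\varepsilon\le1/10$. There is a randomized polynomial-time algorithm with the following guarantee for all large $n$. Given any $n$-vertex graph with an independent set of size $(1/2-\varepsilon)n$, it outputs with high probability an independent set of size at least $n^{1-18\varepsilon^2}$.*

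Suppose the fractional chromatic number is at most $2+\varepsilon$, with $\varepsilon\le 2/5$. Then every induced subgraph has independence ratio at least $1/2-\varepsilon/4$. Repeated use of Theorem 1 colors such a graph with $O(n^{9\varepsilon^2/8})$ colors, where [KMS98] gives $n^{O(\varepsilon)}$.

Our second result gives the exact value of a spectral assumption at a fixed $\lambda$. Define
$$\theta_\lambda=\frac1{4-2\lambda},\qquad F_\lambda(\alpha)=\max\Big\{0,\ \frac{\alpha-\theta_\lambda}{1-2\theta_\lambda}\Big\}.$$

**Theorem 2.** *Fix $0<\lambda<1-1/\sqrt2$, $0<\alpha<1/2$ and $\eta>0$. Consider regular $n$-vertex graphs with an independent set of size $\alpha n$.*

1. *If at most $r$ eigenvalues lie below $-\lambda$, an independent set of size $(F_\lambda(\alpha)-\eta)n$ can be found in time $n^{O(r+1)}$.*
2. *If $\lambda_2\le\lambda$, such a set can be found in time $\exp(O(n^{1-c}))$, for some $c=c(\lambda,\eta)>0$.*
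3. *Finding an independent set of size $(F_\lambda(\alpha)+\eta)n$ is NP-hard, even if all eigenvalues except the largest and the smallest lie in $[-\lambda,\lambda]$.*

As $\lambda\to0$, the curve $F_\lambda$ tends to Hsieh's guarantee, which is therefore optimal.

The main question of [BHK25] is whether large independent sets can be found in 3-colorable one-sided expanders. For a general constant spectral gap, the answer is negative.

**Theorem 3.** *For every $\gamma>0$, it is NP-hard to find an independent set of size $\gamma n$ in a regular 3-colorable graph with $\lambda_2\le0.93$.*

Theorems 2(3) and 3 rely on the hardness theorems of [OAI26a, OAI26b], stated in Appendix A. The algorithms use only standard facts about sum-of-squares relaxations.

**Our Key Idea: a measure-preserving chain.** Arora, Rao and Vazirani [ARV09] showed how to join the matchings produced by failed Gaussian roundings into long paths. Lee [Lee05] sharpened the argument, and Sherman [She09] gave a version with a sequence of correlated Gaussians. Arora, Chlamtáč and Charikar [ACC06] brought matching removal and chaining to graph coloring. The closest predecessor of Theorem 1 is Karakostas's vertex cover algorithm [Kar09], which uses [ARV09] to handle $\varepsilon=O(1/\sqrt{\log n})$.

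We follow this overall plan, but join the matchings differently. The earlier arguments use Gaussian isoperimetry or reverse hypercontractivity between steps. We use a change of variables that maps the relevant measure to itself.

**What Remains Open.** We do not obtain independent sets of size $n^{1-o(1)}$ for fixed $\varepsilon$. Remark 4.6 shows that the property of the relaxation we use cannot give an exponent loss of $o(\varepsilon^2)$. Theorem 2 leaves open the range $\lambda\ge1-1/\sqrt2$, and whether its second part can be done in polynomial time.

## 2 Technical Overview

### 2.1 Rounding on Arbitrary Graphs

The relaxation gives unit vectors $v_x$ that are nearly antipodal across edges. The rounding of [KMS98] draws a Gaussian $g$ and keeps the vertices with $\langle g,v_x\rangle\ge t$, a fraction of roughly $e^{-t^2/2}$. A union bound over neighbors requires $t^2\approx\varepsilon\log n$.

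That analysis sees one edge at a time, but the relaxation also controls long walks. Along a walk $x_0,x_1,\dots$, the vectors $(-1)^iv_{x_i}$ stay positively correlated for about $1/\varepsilon$ steps. Suppose that failure of the rounding let us push a Gaussian projection up by about $t$ at each step. None of the $n$ projections is likely to exceed $O(\sqrt{\log n})$. Failure would then force $t=O(\varepsilon\sqrt{\log n})$, which is the bound we want.

The obstacle is that a vertex is selected only with polynomially small probability, so matched edges need not join into walks. We replace the threshold by the weight $e^{t\langle g,v_x\rangle}$. Under these weights, a pair $(x,g)$ has the form $g=h+tv_x$, where $x$ is uniform and $h$ is an independent Gaussian.

Suppose the weighted graph always has a perfect fractional matching. Moving from $x$ to its partner $y$ preserves the law of the pair. Hence $g-tv_y$ is again a Gaussian independent of the current vertex, and so is its negative. The step
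$$(x,h)\longmapsto(y,\ tv_y-tv_x-h)$$
can therefore be repeated. Up to alternating signs, each repetition pushes the Gaussian by about $2t$ in nearly the same direction.

### 2.2 Rounding on Expanders

Like [BHK25, Hsi25], we condition until the global correlation is small and output the vertices with marginal above $1/2$. Adjacent vertices with marginals $p,q$ have covariance $-pq$, and the spectrum limits how much negative covariance the edges can carry. We rescale each variable by a function of its marginal, chosen to make this limit tight on our hard instances.

## 3 Preliminaries

**Notations.** We write $\mathbb E_x$ for the average over a uniform vertex. The eigenvalues of a regular graph are those of its random walk matrix $P$. The standard Gaussian measure is $\mathcal N$. We use the tail bound $\Pr[Z\ge b]\le e^{-b^2/2}$ for a standard normal $Z$ and $b\ge0$. As usual, we suppress exponentially small numerical errors.

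### 3.1 Background on Sum-of-Squares

A degree-$D$ pseudo-expectation $\tilde{\mathbb E}$ is a linear functional on polynomials of degree at most $D$ that maps 1 to 1 and is nonnegative on squares. We impose the constraints
$$X_x^2=X_x\ \ (x\in V),\qquad X_xX_y=0\ \ (xy\in E),\qquad \mathbb E_xX_x\ge\alpha. \tag{1}$$
The equalities must hold after multiplication by any polynomial, and the inequality after multiplication by any square, within the degree bound. If an independent set of size $\alpha n$ exists, such a functional can be computed in time $n^{O(D)}$ [Las01, Par00].

Write $p_x=\tilde{\mathbb E}X_x$. On an edge, $1-X_x-X_y$ equals its own square, so $p_x+p_y\le1$. Thus $\{x:p_x>1/2\}$ is independent.

**Fact 3.1** (Conditioning [BRS11, RT12]). *For every integer $s\ge1$, if (1) is feasible, one can find in time $n^{O(s)}$ a degree-4 pseudo-expectation satisfying (1) with $\mathbb E_{x,y}(\tilde{\mathbb E}X_xX_y-p_xp_y)^2\le1/s$.*

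### 3.2 Gaussian Shifts

**Fact 3.2.** *If $h\sim\mathcal N$ and $v$ is a unit vector, then $g=h+tv$ has density $\exp(t\langle g,v\rangle-t^2/2)$ with respect to $\mathcal N$.*

This follows by dividing the two Gaussian densities.

## 4 Independent Sets on Arbitrary Graphs

We prove Theorem 1 by rounding the following kind of vector solution.

**Definition 4.1.** Unit vectors $(v_x)_{x\in V}$ are *$\varepsilon$-alternating* for a graph if every walk $x_0,\dots,x_\ell$ in it satisfies
$$(-1)^\ell\langle v_{x_0},v_{x_\ell}\rangle\ge1-4\varepsilon\ell.$$

> **Algorithm 1 (Tilted rounding).**
>
> **Input:** An $n$-vertex graph, unit vectors $v_x\in\mathbb R^d$, and $t>0$.
>
> **Output:** An independent set.
>
> **Operation:**
> 1. Draw $g\sim\mathcal N$. Give each vertex the weight $w_g(x)=\frac1n\exp(t\langle g,v_x\rangle-t^2/2)$.
> 2. Process the edges in a fixed order. At $xy$, let $m_g(x,y)=m_g(y,x)$ be the smaller of the two remaining weights, and subtract it from both.
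> 3. Output the set $J_g$ of vertices with positive remaining weight.

Each edge exhausts one of its endpoints, so $J_g$ is independent. Set $m_g=0$ on non-edges. The final remaining weight of $x$ is
$$\ell_g(x)=w_g(x)-\sum_ym_g(x,y)\ge0.$$

**Theorem 4.2.** *Suppose the vectors are $\varepsilon$-alternating. Let $k\ge1$ be an integer with $A:=2k-4\varepsilon k^2>0$, and set $t=(1+\sqrt{2\ln 8n})/A$. Then*
$$\mathbb E_g|J_g|\ \ge\ \frac n{4k}\exp\Big(-\frac{t^2}2-t\sqrt{2\ln4k}\Big).$$

### 4.1 A Walk on Vertices and Gaussians

Let $\nu$ be the law of $(x,h)$, where $x$ is a uniform vertex and $h\sim\mathcal N$ is independent of it. Define the bijection $T(x,h)=(x,h+tv_x)$ of $V\times\mathbb R^d$. By Fact 3.2, $T$ carries $\nu$ to the probability measure
$$\nu_t(x,dg)=w_g(x)\,\mathcal N(dg).$$

One step of our walk from the state $(x,h)$ is defined as follows. Put $g=h+tv_x$.

- For each neighbor $y$, move to $(y,\ tv_y-g)$ with probability $m_g(x,y)/w_g(x)$.
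- Stop with the remaining probability $\ell_g(x)/w_g(x)$.

Start at $(x_0,h_0)\sim\nu$. Let $L=\mathbb E_g\sum_x\ell_g(x)$ be the expected total remaining weight.

**Lemma 4.3.** *For every $i\ge0$ and every measurable set $S$,*
$$\Pr[\text{the walk completes $i$ steps and }(x_i,h_i)\in S]\le\nu(S).$$
*Moreover, the walk completes $k$ steps with probability at least $1-kL$.*

*Proof.* Consider one step from $(x,h)\sim\nu$. The pair $(x,g)$ has law $\nu_t$, so the probability of stopping is exactly $L$.

On the event that the walk moves, the pair $(y,g)$ has the measure
$$\sum_x w_g(x)\frac{m_g(x,y)}{w_g(x)}\,\mathcal N(dg)=\sum_xm_g(x,y)\,\mathcal N(dg)\le w_g(y)\,\mathcal N(dg).$$
This is dominated by $\nu_t$. Applying $T^{-1}$ shows that the measure of $(y,g-tv_y)$ is dominated by $\nu$. Negating the second coordinate preserves $\nu$, so the measure of the new state is also dominated by $\nu$.

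The transition acts monotonically on measures, so the first claim follows by induction. It implies that the probability of stopping at any given step is at most $L$. Summing over $k$ steps gives the second claim. ∎

### 4.2 Long Walks Are Unlikely

**Lemma 4.4.** *Under the hypotheses of Theorem 4.2, $L\ge1/(2k)$.*

*Proof.* Suppose the walk completes $k$ steps. Then $x_0,\dots,x_k$ is a walk in the graph, and
$$h_{i+1}=tv_{x_{i+1}}-tv_{x_i}-h_i.$$
With $u_i=(-1)^iv_{x_i}$ and $H_i=(-1)^ih_i$, this reads
$$H_{i+1}=H_i+t(u_i+u_{i+1}).$$
Sum over $i$ and take the inner product with $u_0=v_{x_0}$. Definition 4.1 gives
$$\langle H_k,v_{x_0}\rangle-\langle h_0,v_{x_0}\rangle\ \ge\ t\sum_{i=0}^{k-1}\big(2-4\varepsilon(2i+1)\big)=tA=1+\sqrt{2\ln8n}.$$
Hence at least one of the following holds:

- $\langle h_0,v_{x_0}\rangle\le-1$;
- $\max_{x\in V}|\langle h_k,v_x\rangle|\ge\sqrt{2\ln8n}$.

The first event has probability less than $1/4$, since $\langle h_0,v_{x_0}\rangle$ is standard normal. By Lemma 4.3 and a union bound, the probability that the walk completes $k$ steps and the second event occurs is at most $2n/(8n)=1/4$.

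So the walk completes $k$ steps with probability at most $1/2$. Lemma 4.3 now gives $1-kL\le1/2$. ∎

### 4.3 Analysis of Algorithm 1

*Proof of Theorem 4.2.* Let $b=\sqrt{2\ln4k}$, and call $x$ *heavy* if $\langle g,v_x\rangle>t+b$. Under $\nu_t$, the quantity $\langle g,v_x\rangle-t$ is standard normal. Therefore
$$\mathbb E_g\sum_{x\text{ heavy}}w_g(x)\le e^{-b^2/2}=\frac1{4k}.$$
Every other vertex has weight at most $e^{t^2/2+tb}/n$. Since $\ell_g\le w_g$ and $\ell_g$ vanishes outside $J_g$, Lemma 4.4 gives
$$\frac1{2k}\le L\le\frac1{4k}+\frac{e^{t^2/2+tb}}n\,\mathbb E_g|J_g|.$$
Rearranging proves the theorem. ∎

It remains to obtain alternating vectors from the relaxation.

**Lemma 4.5.** *Let $0<\varepsilon<\varepsilon'<1/2$, and suppose $G$ has an independent set of size $(1/2-\varepsilon)n$. In polynomial time one can find a set $U$ of at least $(\varepsilon'-\varepsilon)n$ vertices, together with $\varepsilon'$-alternating vectors for $G[U]$.*

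*Proof.* Take a degree-4 pseudo-expectation satisfying (1) with $\alpha=1/2-\varepsilon$. Let $U=\{x:p_x\ge1/2-\varepsilon'\}$. Then
$$1/2-\varepsilon\le\mathbb E_xp_x\le1/2-\varepsilon'+|U|/n,$$
which is the size bound.

Put $Y_x=2X_x-1$, so $Y_x^2=1$. Choose unit vectors with $\langle v_x,v_y\rangle=\tilde{\mathbb E}Y_xY_y$. On an edge of $G[U]$,
$$1+\tilde{\mathbb E}Y_xY_y=2(1-p_x-p_y)\le4\varepsilon'.\tag2$$

Let $a,b,c$ each have the form $\pm Y_x$. The polynomial $Q=1-ab-bc+ac$ satisfies $Q^2=4Q$ modulo the constraints, so $\tilde{\mathbb E}Q\ge0$. This is the triangle inequality for $\operatorname{dist}(a,b)=1-\tilde{\mathbb E}ab$.

For a walk $x_0,\dots,x_\ell$ in $G[U]$, consider the sequence $(-1)^iY_{x_i}$. By (2), consecutive terms are at distance at most $4\varepsilon'$. The endpoints are thus at distance at most $4\varepsilon'\ell$, as Definition 4.1 requires. ∎

*Proof of Theorem 1.* Apply Lemma 4.5 with $\varepsilon'=1.01\varepsilon$, so $|U|\ge\varepsilon n/100$. Let $k$ be an integer nearest to $1/(4\varepsilon')$. Then
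$$A=2k-4\varepsilon'k^2=\frac1{4\varepsilon'}-4\varepsilon'\Big(k-\frac1{4\varepsilon'}\Big)^2\ge\frac{1-4\varepsilon'^2}{4\varepsilon'}.$$
For $\varepsilon\le1/10$, this gives $A^{-2}\le17.8\,\varepsilon^2$.

Run Algorithm 1 on $G[U]$ with $t$ as in Theorem 4.2. Since $k$ is constant and $t^2/2=(A^{-2}+o(1))\ln|U|$,
$$\mathbb E|J_g|\ge n^{1-17.8\varepsilon^2-o(1)}\ge2n^{1-18\varepsilon^2}$$
for large $n$. As $|J_g|\le n$, one run reaches half its expectation with probability at least $1/n$. Return the best of $n^2$ independent runs. ∎

**Remark 4.6** (The quadratic dependence is optimal in Theorem 4.2). On $V=\{\pm1\}^d$, join $x$ to $y$ when $y$ is within Hamming distance $2\varepsilon d$ of $-x$. The vectors $x/\sqrt d$ are $\varepsilon$-alternating. If $I$ is independent, then $I$ and $-I$ are at distance more than $2\varepsilon d$. Two subsets of the cube of density $\mu$ are within distance $\sqrt{2d\ln(1/\mu)}$ [Mar86]. Hence $|I|\le e^{-2\varepsilon^2d}\,2^d\le n^{1-2\varepsilon^2}$.

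## 5 Independent Sets on Spectral Expanders

We prove the first two parts of Theorem 2. Write $\theta=\theta_\lambda$. The assumption $\lambda<1-1/\sqrt2$ gives $\lambda(4-2\lambda)<1$, that is, $\theta>\lambda$.

> **Algorithm 2.**
>
> **Input:** A regular graph with at most $r$ eigenvalues below $-\lambda$.
>
> **Output:** An independent set.
>
> **Operation:** Apply Fact 3.1 with $s=\lceil16(r+1)/(\lambda^4\eta^2)\rceil$. Output $J=\{x:p_x>1/2\}$.

### 5.1 The Spectrum Constrains the Marginals

Let $p_*=\lambda/(1+\lambda)$, and define the continuous function
$$\varphi(p)=\begin{cases}\dfrac p{\lambda(1-p)},&0\le p\le p_*,\\[2mm]2+\lambda-\dfrac\lambda p,&p_*\le p\le1.\end{cases}$$

**Lemma 5.1.** *The marginals in Algorithm 2 satisfy $\mathbb E_x\varphi(p_x)\le1+\eta$.*

*Proof.* Choose vectors $z_x$ with $\langle z_x,z_y\rangle=\tilde{\mathbb E}X_xX_y-p_xp_y$. Set $f_x=p_x/(\lambda(1-p_x))$ if $p_x\le p_*$, and $f_x=1$ otherwise. Let $u_x=(f_x/p_x)z_x$, with $u_x=0$ if $p_x=0$.

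Every edge has $\langle u_x,u_y\rangle=-f_xf_y$. Also, $\|z_x\|^2=p_x(1-p_x)$ gives
$$2f_x-\lambda\|u_x\|^2=\varphi(p_x).$$

Let $K_{xy}=\langle u_x,u_y\rangle/n$. The scale factors $f_x/p_x$ are at most $2/\lambda$, so $\|K\|_F\le4/(\lambda^2\sqrt s)$. Let $\Pi$ project onto the eigenvectors of $P$ with eigenvalue below $-\lambda$. Then $P\succeq-\lambda I-\Pi$, and $\operatorname{tr}(\Pi K)\le\sqrt r\,\|K\|_F\le\eta$. Since $K\succeq0$,
$$\mathbb E_{xy\in E}f_xf_y=-\operatorname{tr}(PK)\le\lambda\,\mathbb E_x\|u_x\|^2+\eta.$$

Finally, $f_xf_y\ge f_x+f_y-1$ because $f\le1$. By regularity, the left side is at least $2\mathbb E_xf_x-1$. Rearranging proves the lemma. ∎

### 5.2 Analysis of Algorithm 2

*Proof of Theorem 2(1).* We claim that for all $p\in[0,1]$,
$$p\le\theta\varphi(p)+(1-2\theta)\mathbf 1[p>1/2].\tag3$$
For $p\le p_*$, this follows from $\theta>\lambda$. On $[p_*,1]$, the function $\theta\varphi(p)-p$ is concave. It is nonnegative at $p_*$, zero at $1/2$, and equal to $2\theta-1$ at 1. This proves (3).

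Averaging (3) and applying Lemma 5.1 gives
$$\alpha\le\theta(1+\eta)+(1-2\theta)|J|/n.$$
Since $\theta/(1-2\theta)=1/(2-2\lambda)\le1$, we get $|J|/n\ge F_\lambda(\alpha)-\eta$. ∎

*Proof of Theorem 2(2).* Choose $\lambda'\in(\lambda,1-1/\sqrt2)$ so close to $\lambda$ that $F_{\lambda'}\ge F_\lambda-\eta/2$ on $[0,1/2]$. Let $r$ count the eigenvalues below $-\lambda'$. For odd $j$,
$$0\le\operatorname{tr}P^j\le1+n\lambda^j-r\lambda'^{\,j}.$$
Take the least odd $j\ge\ln n/\ln(1/\lambda)$. Then $r\le2\lambda'^{-j}=O(n^\beta)$, where $\beta=\ln\lambda'/\ln\lambda<1$. Now apply part (1) with $\lambda'$ and $\eta/2$. ∎

## Appendix A: Hardness of Finding Independent Sets in Expanders

As in [BHK25, BHSV25], we overlay a hard graph of small total weight with edges that determine the spectrum. Hardness of search problems is under Turing reductions. We use two results.

**Fact A.1** [OAI26a]. *Minimum vertex cover is NP-hard to approximate within any constant factor below 2.*

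**Fact A.2** [OAI26b]. *For every fixed $0<\delta<1/3$, it is NP-hard to distinguish 3-colorable graphs from graphs of independence ratio below $\delta$.*

A *weighted instance* is a symmetric stochastic $n\times n$ matrix $P$ with zero diagonal, whose entries are multiples of $1/D$ for an integer $D\le\operatorname{poly}(n)$. Its edges are its positive entries. It suffices to prove hardness for weighted instances.

**Lemma A.3.** *A weighted instance can be converted in polynomial time to a simple regular graph with the following properties.*

- *Its spectrum is that of $P$, together with eigenvalues of absolute value at most $n^{-1/2}$.*
- *Proper colorings of $P$ lift to it, and independent sets lift with the same density.*
- *An independent set of density $\gamma$ in it yields one of density at least $\gamma-n^{-1/2}$ in $P$.*

*Proof.* Take a prime $q\ge\max(D,n)$ of polynomial size. On $V\times\mathbb F_q^2$, join $(x,a,b)$ to $(y,a',b')$ if
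$$b+b'-aa'\in\{0,\dots,DP_{xy}-1\}.$$
This graph is simple and $Dq$-regular. Projection to $V$ maps edges to edges, which gives the lifts.

For fixed $s$, let $B_s$ be the matrix of the relation $b+b'-aa'=s$. Its rows are the nonvertical lines of $\mathbb F_q^2$. Two distinct such lines meet once if their slopes differ, and never otherwise. Thus $B_sB_s^\top$ has eigenvalue $q^2$ on constants and eigenvalues $q$ or $0$ on their orthogonal complement.

The new walk matrix acts as $P$ on functions that are constant on fibers. On functions with mean zero in each fiber, its $(x,y)$ block has norm at most $P_{xy}/\sqrt q$. Its norm there is therefore at most $q^{-1/2}$.

If $P_{xy}>0$, the expander mixing lemma for $B_0$ gives an edge between any subsets of the two fibers of density above $q^{-1/2}$. So the fibers in which an independent set has density above $q^{-1/2}$ are independent in $P$. They form at least a $\gamma-q^{-1/2}$ fraction of $V$. ∎

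### A.1 The Matching Lower Bound

**Lemma A.4.** *For all $\varepsilon,\gamma>0$, it is NP-hard to find $\gamma m$ independent vertices in an $m$-vertex graph that has a perfect matching and an independent set of size $(1/2-\varepsilon)m$.*

*Proof.* We may assume $\gamma\le\varepsilon/2\le1/4$. We use such an algorithm to approximate vertex cover. By [NT75], it suffices to treat $m$-vertex graphs whose minimum cover has size at least $m/2$.

If the independence ratio is below $(1-\varepsilon)/2$, the whole vertex set is a $2/(1+\varepsilon)$-approximation. Otherwise, take a maximal matching. Either at least $\gamma m$ vertices are unmatched, or the matched vertices induce a valid input for the algorithm. In both cases we obtain $\gamma m/2$ independent vertices, and hence a $(2-\gamma)$-approximation. Returning the best cover found proves the lemma by Fact A.1. ∎

*Proof of Theorem 2(3).* Choose a rational $\zeta<1/2$ with $F_\lambda(\alpha)<\zeta\le F_\lambda(\alpha)+\eta/2$. Then $\zeta+(1-2\zeta)\theta_\lambda>\alpha$. So there are a rational $\lambda'\in(0,\lambda)$ and an $\varepsilon>0$ with
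$$\zeta+(1-2\zeta)(1-2\varepsilon)\theta_{\lambda'}>\alpha.\tag4$$

Let $G$ be an instance of Lemma A.4 on a set $S$ of size $m$. Let $M$ be the adjacency matrix of a perfect matching in $G$. Add disjoint sets $Z$ and $O$ with
$$|Z|=\zeta n,\qquad |O|=(1-\lambda')m+|Z|,\qquad n=\frac{(2-\lambda')m}{1-2\zeta}.$$
Taking a constant number of disjoint copies of $G$ makes these integers. Extending matrices by zeros, define
$$P_0=\lambda'M+\frac{a\mathbf 1_O^\top+\mathbf 1_Oa^\top}{|O|},\qquad a=(1-\lambda')\mathbf 1_S+\mathbf 1_Z.$$
This matrix is symmetric and stochastic. Its second summand has one positive and one negative eigenvalue. By interlacing, all eigenvalues of $P_0$ except the two extreme ones lie in $[-\lambda',\lambda']$.

Let $A_G$ be the adjacency matrix of $G$, let $d$ be its degree vector, and let $C$ be the walk matrix of the complete graph on $O$. The symmetric matrix
$$R=A_G-\frac{d\mathbf 1_O^\top+\mathbf 1_Od^\top}{|O|}+\frac{\sum_xd_x}{|O|}\,C$$
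has zero row sums. For $\tau=n^{-3}$ and large $n$, the matrix $P=P_0+\tau R$ is a weighted instance whose non-extreme eigenvalues lie in $[-\lambda,\lambda]$. Its edges are those of $G$ and all pairs that meet $O$.

The promised independent set of $G$, together with $Z$, has density above $\alpha$ by (4). Conversely, an independent set of size $(F_\lambda(\alpha)+\eta-o(1))n$ has at most one vertex in $O$. It therefore has at least $(\eta/2-o(1))n$ vertices in $S$. Lemmas A.3 and A.4 finish the proof. ∎

### A.2 Exactly 3-Colorable Expanders

*Proof of Theorem 3.* Take an $m$-vertex instance $G$ of Fact A.2 with $\delta<\gamma$. We first make it a weighted instance $W$, on a vertex set $V$ consisting of three copies of $G$. Give each edge weight $1/m$. Join the three copies of a vertex $u$ by a triangle with edge weights $(1-\deg(u)/m)/2$. The independence ratio does not increase. Shifting the colors cyclically between copies shows that 3-colorability is preserved.

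Define two walks on $\mathbb Z_8\times V\times V$, from the state $(i,u,v)$.

- $P_0$ moves to layer $j=i\pm1$, each with probability $1/2$. It resamples $v$ uniformly if $0\in\{i,j\}$, and resamples $u$ uniformly if $4\in\{i,j\}$. It makes no other change.
- $P_1$ stays in layer $i$. It moves $u$ according to $W$ if $i\in\{0,\pm1,\pm2\}$, and moves $v$ according to $W$ otherwise.

Both are symmetric. Let $P=0.99P_0+0.01P_1$.

*Expansion.* Split the functions of $(u,v)$ into four orthogonal subspaces: constants, mean-zero functions of $u$, mean-zero functions of $v$, and the rest.

- On constants, $P_0$ acts as the walk on the 8-cycle, whose second eigenvalue is $\cos(\pi/4)$.
- On each of the next two subspaces, resampling cancels the edges at one layer. What remains is a 7-vertex path with weights $1/2$, which has norm $\cos(\pi/8)$.
- On the last subspace, two 3-vertex paths remain, with norm $\cos(\pi/4)$.

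Hence $\lambda_2(P)\le0.99\cos(\pi/8)+0.01<0.93$.

*Soundness.* The edges of $P_1$ partition the vertices into copies of $W$. So the independence ratio of $P$ is at most that of $G$.

*Completeness.* Let $c:V\to\mathbb Z_3$ be a proper coloring of $W$. Define $s(0)=s(2)=1$ and $s(1)=2$, so that $s(b)\notin\{0,b\}$ for every $b$. With $a=c(u)$ and $b=c(v)$, color $(i,u,v)$ as follows.

| layer $i$ | $0$ | $\pm1$ | $\pm2$ | $\pm3$ | $4$ |
|---|---|---|---|---|---|
| color | $a$ | $a+s(b)$ | $a+b$ | $s(a)+b$ | $b$ |

Consecutive entries differ for all $a,b$. Layer 0 ignores $v$ and layer 4 ignores $u$, so every edge of $P_0$ is properly colored. The first three entries are injective in $a$ for fixed $b$, and the last two are injective in $b$ for fixed $a$. So every edge of $P_1$ is properly colored as well.

Lemma A.3 and Fact A.2 complete the proof. ∎
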